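\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage[margin=2.8cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Rn}{{\mathbb R^n}}
\newcommand{\Sn}{{\mathbb S^{n-1}}}
\newcommand{\mm}{\mathfrak m}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title{\bf\Large Endpoint Fefferman--Stein Inequality for Gradients of
Maximal Functions with Respect to General Weights
\footnotetext{2020 \emph{Mathematics Subject Classification}.
Primary 42B25; Secondary 46E35, 26D10, 28A75.
\endgraf\emph{Key words and phrases}. Maximal function,
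Fefferman--Stein inequality, endpoint Sobolev estimate,
integral geometry, Carleson packing.}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}
\begin{minipage}{13cm}
{\small{\bf Abstract}\quad
Let $n\ge2$ and let $M$ be the centered Hardy--Littlewood maximal
operator over Euclidean balls. We show that, for every weight $w$ and
every $f\in W^{1,1}(\Rn)$,
\begin{align*}
\int_\Rn|\nabla Mf(x)|w(x)\,dx\le C_n\int_\Rn|\nabla f(x)|Mw(x)\,dx .
\end{align*}
No condition is imposed on $w$ and no Orlicz bump is needed.
This is the limiting case $\alpha=0$ of a family of Lorentz inequalities
that follows from the work of Hu, Yang, and Yuan. The case $w\equiv1$ is
the question of Haj\l asz and Onninen, recently settled by OpenAI in the
plane and by Long in all dimensions; our proof does not use their
results. The inequality is false if balls are replaced by cubes.
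It implies an estimate for general measures, an $\ell^1$-valued
inequality, and an $A_1$ estimate with the optimal dependence on the weight.}
\end{minipage}
\end{center}

\tableofcontents

\section{Introduction}

In this article, $n\ge2$, functions take real values, and a \emph{weight}
is any nonnegative locally integrable function on $\Rn$.
For $\alpha\in[0,n)$ and $f\in L^1_{\rm loc}(\Rn)$, the
\emph{centered fractional maximal function} of $f$ is
\begin{align*}
M_\alpha f(x):=\sup_{r\in(0,\infty)}\frac{r^\alpha}{|B(x,r)|}
\int_{B(x,r)}|f(y)|\,dy,\quad x\in\Rn ,
\end{align*}
and $M_\alpha\mu$ is defined in the same way for a measure $\mu$.
The operator $M:=M_0$ is the \emph{Hardy--Littlewood maximal operator}.

Fefferman and Stein \cite{FS} proved that, for every weight $w$,
\begin{align}\label{eq:FS}
\|Mf\|_{L^{1,\infty}(w)}\le C_n\int_\Rn|f|\,Mw\,dx .
\end{align}
Endpoint inequalities of this form, valid for all weights, are fragile.
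The analogue of \eqref{eq:FS} is false for the Hilbert transform
\cite{RT}, and its fractional version is false for the Riesz potential
$I_\alpha$ \cite{CPSS}. The usual remedy is to enlarge the maximal
function of the weight by an Orlicz bump.

Recent work shows that no bump is needed for potentials when the datum is
a gradient. Bortz et al.\ \cite{BMOPR} proved that
$\int|u|\,d\mu\le C_n\int|\nabla u|M_1\mu\,dx$ for every locally finite
nonnegative Borel measure $\mu$ and $u\in C^\infty_{\rm c}(\Rn)$.
Answering a question from that paper, Hu, Yang, and Yuan \cite{HYY}
obtained in particular that, for $\alpha\in(0,n)$ and $p:=\frac n{n-\alpha}$,
\begin{align*}
\|I_\alpha\nabla u\|_{L^{p,1}(\mu)}
\le C_{n,\alpha}\int_\Rn|\nabla u|(M\mu)^{\frac1p}\,dx .
\end{align*}
Their estimates also apply to maximal functions. They give, for
$\alpha\in(0,1)$ and nonnegative $f\in C_{\rm c}^\infty(\Rn)$,
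\begin{align}\label{eq:frac}
\|\nabla M_\alpha f\|_{L^{p,1}(w)}
\le C_{n,\alpha}\int_\Rn|\nabla f|(Mw)^{\frac1p}\,dx;
\end{align}
see Remark~\ref{rem:main}(iii). The unweighted $L^p$ form of
\eqref{eq:frac} is due to Weigt \cite{WeigtFrac}. The method of \cite{HYY}
sums over all scales by means of a geometric series that converges only
for $p>1$, so it gives no information at $\alpha=0$.

At $\alpha=0$, even the unweighted problem was open until recently.
Kinnunen \cite{Kinnunen} showed that $|\nabla Mf|\le M(|\nabla f|)$, so that
$M$ is bounded on $W^{1,p}(\Rn)$ for $p>1$. Haj\l asz and Onninen
\cite{HO} asked whether
\begin{align}\label{eq:HO}
\|\nabla Mf\|_{L^1(\Rn)}\le C_n\|\nabla f\|_{L^1(\Rn)} .
\end{align}
Kurka \cite{Kurka} proved this on the line; for uncentered operators, see
\cite{APL,Luiro,Tanaka,WeigtCubes}. In 2026, \eqref{eq:HO} was established
for $n=2$ by OpenAI \cite{OpenAI}, and then for all $n\ge2$, and for all
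convex bodies with $C^{1,\theta}$ boundary, by Long \cite{Long}.
Our main result is that \eqref{eq:frac} holds at $\alpha=0$ for every weight.

\begin{theorem}\label{thm:main}
There is a positive constant $C_n$, depending only on $n$, with the
following property. For any $f\in W^{1,1}(\Rn)$, one has
$Mf\in W^{1,1}_{\rm loc}(\Rn)$ and, for any weight $w$,
\begin{align}\label{eq:main}
\int_\Rn|\nabla Mf(x)|w(x)\,dx\le C_n\int_\Rn|\nabla f(x)|Mw(x)\,dx .
\end{align}
\end{theorem}

\begin{remark}\label{rem:main}
\begin{enumerate}[{\rm(i)}]
\item For $w\equiv1$, \eqref{eq:main} is the known inequality
\eqref{eq:HO}. We do not use that inequality, so the argument below
also proves it.

\item Kinnunen's pointwise bound and \eqref{eq:FS} give \eqref{eq:main}
with the $L^{1,\infty}(w)$ quasi-norm on the left. They cannot give the
strong estimate, because $M(|\nabla f|)\notin L^1(\Rn)$ unless $f=0$.

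\item Here is the derivation of \eqref{eq:frac}. Suppose that $M_\alpha f$
is differentiable at $x$ and that $B=B(x,r)$ realizes the supremum.
Optimality of $r$ gives
$|\nabla M_\alpha f(x)|\le(n-\alpha)r^{\alpha-1}f_B$, as in
\cite{KS,WeigtFrac}, and also $f_{2B}\le2^{-\alpha}f_B$. Hence
\begin{align*}
|\nabla M_\alpha f(x)|\le\frac{n\,r^{\alpha-1}}{1-2^{-\alpha}}(f_B-f_{2B})
\le\frac{C_n}{1-2^{-\alpha}}\int_\Rn\frac{|f(x)-f(y)|}{|x-y|^{n+1-\alpha}}\,dy,
\end{align*}
and one applies \cite[Proposition~3.1]{HYY} to the level sets of $f$.
\end{enumerate}
\end{remark}

Since $w$ is arbitrary, it can be replaced by a singular measure.

\begin{corollary}\label{cor:measure}
Let $\mu$ be a locally finite nonnegative Borel measure on $\Rn$,
$f\in C_{\rm c}^\infty(\Rn)$, and $X_f$ the set of points at which $Mf$ is
differentiable. Then
\begin{align*}
\int_{X_f}|\nabla Mf|\,d\mu\le C_n\int_\Rn|\nabla f|\,M\mu\,dx .
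\end{align*}
\end{corollary}

The vector-valued maximal inequality of \cite{FS} in $L^p(\ell^q)$ fails
when $p=1$ or $q=1$. For gradients, we can take $q=1$ and any finite $p\ge1$.

\begin{corollary}\label{cor:vector}
For any $p\in[1,\infty)$ and $\{f_j\}_{j\in\mathbb N}\subset W^{1,1}(\Rn)$,
\begin{align*}
\bigg\|\sum_j|\nabla Mf_j|\bigg\|_{L^p(\Rn)}
\le C_n\,p\,\bigg\|\sum_j|\nabla f_j|\bigg\|_{L^p(\Rn)} .
\end{align*}
\end{corollary}

A positive weight $v$ belongs to $A_1$ if
$[v]_{A_1}:=\|Mv/v\|_{L^\infty(\Rn)}<\infty$. The next result is the
counterpart, at $\alpha=0$, of the sharp $A_1$ estimate in \cite{HYY}.

\begin{corollary}\label{cor:A1}
For any $v\in A_1$ and $f\in W^{1,1}(\Rn)$,
$\|\nabla Mf\|_{L^1(v)}\le C_n[v]_{A_1}\|\nabla f\|_{L^1(v)}$.
The exponent $1$ of $[v]_{A_1}$ cannot be lowered.
\end{corollary}

Unlike \eqref{eq:FS}, Theorem~\ref{thm:main} depends on the shape of the
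averaging sets.

\begin{proposition}\label{pro:cubes}
Let $M_\square$ be the centered maximal operator over axis-parallel cubes.
There is no constant $C$ such that
$\int|\nabla M_\square f|w\,dx\le C\int|\nabla f|Mw\,dx$
for all weights $w$ and all $f\in C_{\rm c}^\infty(\Rn)$.
\end{proposition}

Let us describe the proof of Theorem~\ref{thm:main}. A general weight can
concentrate on the worst point of every cube at every scale. We therefore
cannot average over the center of the optimal ball, and must bound
$\nabla Mf$ pointwise by a family of numbers that satisfies a Carleson
packing condition (Proposition~\ref{pro:domination}). The gradient is an
integral of $f$ over the optimal sphere. We cut the level sets of $f$ by
lines and call a ball \emph{rough} if the oscillation of $f$ on its
boundary is accounted for by short intervals of these slices. Such
intervals have finite total mass, but one interval may meet optimal
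spheres of arbitrarily many sizes. Optimality of the radius allows us to
discount the contribution near one point of each sphere. The main work is
to show that what remains is summable (Proposition~\ref{pro:rough}).
This rests on an incidence estimate for spheres of different sizes
(Lemma~\ref{lem:incidence}) and on an $L^2$ argument. If the optimal ball
is not rough, then $Mf$ increases in a cone. We can then charge its gradient
to a portion of $\nabla f$ that no much smaller scale can use.

Several tools come from elsewhere. Counting intervals on random lines,
scale by scale, is the method of Cheeger, Kleiner, and Naor \cite{CKN}.
Detecting a dominant direction through increments of $L^1$ norms is an
idea from \cite{ASW,Stolyarov}, and directions are also tracked across
scales in \cite{Long,OpenAI}. The potential in Lemma~\ref{lem:incidence}
is a Lov\'asz extension \cite{Lovasz}, and the $L^2$ argument is of
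C\'ordoba's type \cite{Cordoba}. Charging the variation of a maximal
function to level sets of $f$ is the approach of Weigt
\cite{WeigtFrac,WeigtCubes}.

Section~\ref{sec:prelim} contains preliminary material.
Section~\ref{sec:traces} relates traces on spheres to intervals on lines,
and Section~\ref{sec:rough} proves the packing estimate for rough balls.
The results stated above are proved in Section~\ref{sec:proofs}.

We end with some notation. We write $g_E$ for the mean of $g$ over $E$,
$s_+:=\max\{s,0\}$, and $\sigma$ for $(n-1)$-dimensional Hausdorff measure;
on $\Sn$ we abbreviate $d\sigma(v)$ to $dv$. The standard dyadic grid is
$\mathscr D$, $\ell(Q)$ is the edge length of $Q$, and $tQ$ and $tB$ are
concentric dilates. The length of a segment $I$ is $|I|$. The letters $c$
and $C$, and the constants implicit in $\lesssim$ and $\sim$, are positive
and depend only on $n$, unless we say otherwise.

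\section{Preliminaries}\label{sec:prelim}

From here to the end of the proof of Proposition~\ref{pro:domination},
$f$ is a fixed nonnegative function in $C_{\rm c}^\infty(\Rn)$.
Let $\Lambda:=1000\sqrt n$.

\begin{definition}
A family $\{a_Q\}_{Q\in\mathscr D}$ of nonnegative numbers is a
\emph{Carleson family with constant $K$} if
\begin{align*}
\sum_{Q\in\mathscr D,\,Q\subset R}a_Q\le K\int_{\Lambda R}|\nabla f|\,dx,
\quad\forall\,R\in\mathscr D .
\end{align*}
When $K$ is not mentioned, it depends only on $n$.
A ball $B(x,r)$ is \emph{attached} to $Q\in\mathscr D$ if $x\in3Q$ and
$\ell(Q)\le r\le2\ell(Q)$.
\end{definition}

The following is a form of the Carleson embedding theorem.

\begin{lemma}\label{lem:carleson}
If $\{a_Q\}$ is a Carleson family and $w$ is a weight, then
$\sum_Qa_Qw_Q\lesssim\int_\Rn|\nabla f|Mw\,dx$.
\end{lemma}

\begin{proof}
It suffices to sum over cubes with $\ell(Q)\le\ell_0$, for a fixed power
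$\ell_0$ of $2$. Let $\Omega_t:=\{Mw>ct\}$, with $c$ so small that $w_Q>t$
implies $3\Lambda Q\subset\Omega_t$. Consider the maximal dyadic cubes $R$
with $\ell(R)\le\ell_0$ and $3\Lambda R\subset\Omega_t$. If $\ell(R)<\ell_0$,
then $\dist(y,\Rn\setminus\Omega_t)\sim\ell(R)$ for $y\in\Lambda R$.
Thus the cubes $\Lambda R$ have bounded overlap, and
$\sum_{w_Q>t}a_Q\lesssim\int_{\Omega_t}|\nabla f|$. Now integrate in $t$.
\end{proof}

We need a standard inequality for boundary layers of convex sets.

\begin{lemma}\label{lem:layer}
Let $\Omega$ be open and convex with
$B(x,\frac12)\subset\Omega\subset B(x,6)$. For $h>0$, let
$\Omega_h:=\{y\in\Omega:\dist(y,\partial\Omega)<h\}$. Then
$|\Omega_h|\lesssim h$ and, for any locally Lipschitz $u$ on $\Omega$,
\begin{align*}
\int_{\Omega_h}|u-u_{B(x,\frac12)}|\,dy\lesssim h\int_\Omega|\nabla u|\,dy .
\end{align*}
\end{lemma}

\begin{proof}
For $h\ge\frac14$, this is the Poincar\'e inequality. For $h<\frac14$,
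concavity of $\dist(\cdot,\partial\Omega)$ shows that each ray from $x$
meets $\Omega_h$ in a set of length at most $12h$, lying outside
$B(x,\frac14)$. Integrate $\nabla u$ along these rays, starting from
$\partial B(x,\frac14)$, and use the trace inequality on $B(x,\frac14)$
and the Poincar\'e inequality on $B(x,\frac12)$.
\end{proof}

Fix $\eta\in(0,\frac1{100}]$, depending only on $n$, such that every slab
of width $4\eta$ contains at most a quarter of the measure of $\Sn$.
The next lemma says that, up to summable errors, $f$ is monotone near
each cube.

\begin{lemma}\label{lem:direction}
There are unit vectors $\{e_Q\}_{Q\in\mathscr D}$ and a Carleson family
$\{D_Q\}_{Q\in\mathscr D}$ such that, whenever $z\cdot e_Q\ge\eta\ell(Q)$
and $|z|\le20\ell(Q)$,
\begin{align*}
\int_{30Q}[f(y)-f(y+z)]_+\,dy\lesssim\ell(Q)D_Q .
\end{align*}
\end{lemma}

\begin{proof}
For $j\in\mathbb Z$, let $\psi_j$ be the normalized characteristic function
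of $B(0,4^{-j})$. The infinite convolution
$\phi_j:=\psi_j*\psi_{j+1}*\cdots$ is a probability measure supported in
$\{|y|\le\frac434^{-j}\}$. Put $f_j:=\phi_j*f$ and $F_j:=\phi_j*\nabla f$.
For $j>k$, we have $F_k=\Psi_{k,j}*F_j$, where
$\Psi_{k,j}:=\psi_k*\cdots*\psi_{j-1}$ equals $|B(0,4^{-k})|^{-1}$ on
$B(0,\frac234^{-k})$. Define
\begin{align*}
\Delta_k:=\sum_{j>k}4^{k-j}\left(\Psi_{k,j}*|F_j|-|F_k|\right)\ge0 .
\end{align*}
The sequence $\|F_j\|_{L^1}$ is nondecreasing and bounded by
$\|\nabla f\|_{L^1}$. Hence
\begin{align}\label{eq:telescope}
\sum_{k\in\mathbb Z}\int_\Rn\Delta_k
=\sum_{i\ge1}4^{-i}\sum_{k\in\mathbb Z}
\left(\|F_{k+i}\|_{L^1}-\|F_k\|_{L^1}\right)\le\|\nabla f\|_{L^1}.
\end{align}
This computation applies to any integrable vector field in place of $\nabla f$.

Given $Q$ with $\ell:=\ell(Q)$, choose $k$ with
$60\sqrt n\,\ell\le4^{-k}<240\sqrt n\,\ell$ and let $D_Q:=\int_Q\Delta_k$.
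For $Q\subset R$, this number is unchanged if $\nabla f$ is replaced by
$\mathbf 1_{\Lambda R}\nabla f$. Each $k$ corresponds to two edge lengths,
so \eqref{eq:telescope} shows that $\{D_Q\}$ is a Carleson family.
Choose $x_Q\in Q$ with $\Delta_k(x_Q)\le D_Q/|Q|$ and a unit vector $e=e_Q$
with $e\cdot F_k(x_Q)=|F_k(x_Q)|$. With $B_Q:=B(x_Q,40\sqrt n\,\ell)$, we obtain
\begin{align}\label{eq:betaj}
\sum_{j>k}4^{-j}\beta_j\lesssim\ell D_Q,\quad\text{where}\quad
\beta_j:=\int_{B_Q}\left(|F_j|-e\cdot F_j\right)dy .
\end{align}
Let $\xi\cdot e\ge\gamma|\xi|>0$. If $F\cdot\xi<0$, then
$|F/|F|-e|\ge\gamma$, and so $|F|-e\cdot F\ge\gamma^2|F|/2$. Therefore
\begin{align}\label{eq:onescale}
\int_U[f_j(y)-f_j(y+\xi)]_+\,dy\le2\gamma^{-2}|\xi|\beta_j,
\end{align}
provided that the segments $[y,y+\xi]$, $y\in U$, lie in $B_Q$.

Let $t_j:=2\sum_{i\ge j}4^{-i}$ and let $m$ be the least integer with
$4t_m\le\eta\ell$, so that $k<m\le k+C$. Then
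\begin{align*}
f(y)-f(y+z)
&=\sum_{j\ge m}\left[f_{j+1}(y+t_{j+1}e)-f_j(y+t_je)\right]
+\left[f_m(y+t_me)-f_m(y+z-t_me)\right]\\
&\quad+\sum_{j\ge m}\left[f_j(y+z-t_je)-f_{j+1}(y+z-t_{j+1}e)\right].
\end{align*}
Since $f_j=\psi_j*f_{j+1}$, the $j$th term of either series is an average
of translates of $f_{j+1}-f_{j+1}(\cdot+\xi)$ with
$|\xi-2\cdot4^{-j}e|\le4^{-j}$. Apply \eqref{eq:onescale} to these terms
with $\gamma=\frac13$, and to the middle term with $\gamma=\eta/42$.
The conclusion follows from \eqref{eq:betaj}.
\end{proof}

\section{Trace Estimates via Intervals on Lines}\label{sec:traces}

We parametrize oriented lines by $L=z+\mathbb Rv$, with $v\in\Sn$ and
$z\in v^\perp$, and put $dL:=d\sigma(z)\,dv$. For $t\in\mathbb R$, let
$\mathcal I(L,t)$ be the family of bounded components of
$L\setminus\{f=t\}$. Define a measure $\tau$ on the set of segments by
\begin{align*}
\int\varphi\,d\tau:=\iint\sum_{I\in\mathcal I(L,t)}\varphi(I)\,dt\,dL .
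\end{align*}
Each such segment is determined by its initial point, which lies in
$\{f=t\}$. The one-dimensional area formula thus gives, for any Borel set $U$,
\begin{align}\label{eq:taumass}
\tau(\{I:\overline I\subset U\})
\le\int_\Sn\int_U|v\cdot\nabla f|\,dy\,dv\lesssim\int_U|\nabla f|\,dy .
\end{align}
For $\theta\in(0,1]$ and $Q\in\mathscr D$, let
\begin{align*}
N_\theta(Q):=\int_{\{I\subset30Q,\ |I|\le4\ell(Q)\}}
\min\left\{1,\frac{|I|}{\theta\ell(Q)}\right\}d\tau(I).
\end{align*}
A segment is counted by boundedly many cubes of each size. By
\eqref{eq:taumass}, $\{N_\theta(Q)\}_Q$ is therefore a Carleson family with
constant $C\log\frac2\theta$.

An \emph{atom} is a pair $(y,\delta)\in\Rn\times(0,\infty)$. Let $y_I$ be
the midpoint of $I$, and define a measure $\mm$ on atoms by
\begin{align*}
\int\varphi\,d\mm:=\sum_{i\ge0}2^{-i}\int\varphi(y_I,2^i|I|)\,d\tau(I).
\end{align*}
For a ball $B=B(x,r)$ with boundary $S$, we put
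\begin{gather*}
Y_B:=\{(y,\delta):\dist(y,S)\le\delta\le4r\},\qquad c_B:=f_{B(x,\frac r2)},\\
O(B):=\int_S|f-c_B|\,d\sigma,\qquad
T(B):=\min_{q\in S}\int_S|f(y)-c_B|\frac{|y-q|}r\,d\sigma(y).
\end{gather*}
The quantities $\mm(Y_B)$, $O(B)$, $T(B)$, $N_\theta(Q)$, and $D_Q$ all
scale like $\int|\nabla f|$. When a single ball is under discussion, we
often choose the unit of length so that $r=1$.

For $y\in\Rn$, $v\in\Sn$, and $d>0$, let $b_d(y,v)$ be the measure of the
set of all $t\ne f(y)$ for which the component of
$(y+\mathbb Rv)\setminus\{f=t\}$ containing $y$ has length at most $2d$.
Let $\Phi(s)$ denote either $|s|$ or $s_+$. If $y$ lies on a segment
$[y_-,y_+]$ of direction $v$ and of length at most $2d$, then, for any
$a\in\mathbb R$,
\begin{align}\label{eq:line}
\Phi(f(y)-a)\le b_d(y,v)+\Phi(f(y_-)-a)+\Phi(f(y_+)-a).
\end{align}
Indeed, take $t$ strictly between $a$ and $f(y)$. If the component
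containing $y$ is longer than $2d$, then it contains $y_-$ or $y_+$, and
$t$ lies between $a$ and the value of $f$ at that point.

\begin{lemma}\label{lem:trace}
Let $B=B(x,r)$, let $\Gamma\subset\partial B$ be a Borel set, $d\in(0,r]$,
and $a\in\mathbb R$. Then
\begin{align*}
\int_\Gamma\Phi(f-a)\,d\sigma\lesssim
\mm(\{(y,\delta)\in Y_B:\dist(y,\Gamma)\le d\})
+\frac1d\int_{\{\dist(\cdot,\Gamma)<d\}}\Phi(f-a)\,dy .
\end{align*}
\end{lemma}

\begin{proof}
Use \eqref{eq:line} with $y_\pm=y\pm sv$ and average over
$s\in(\frac d2,d)$. Then integrate against
$|v\cdot\nu(y)|\,dv\,d\sigma(y)$, where $\nu$ is the unit normal to
$\partial B$. By the area formula,
\begin{align}\label{eq:crofton}
\int_\Gamma\int_\Sn b_d(y,v)|v\cdot\nu(y)|\,dv\,d\sigma(y)
\le2\tau(\{I:I\cap\Gamma\ne\emptyset,\ |I|\le2d\}).
\end{align}
For these $I$, the atom $(y_I,|I|)$ is in $Y_B$ and
$\dist(y_I,\Gamma)\le d$. The other two terms contribute at most
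$C\int_\Gamma[\Phi(f-a)]_{B(y,d)}\,d\sigma(y)$, and Fubini's theorem
finishes the proof.
\end{proof}

\begin{lemma}\label{lem:bulk}
Let $B=B(x,r)$ be attached to $Q$ and let $a\in\mathbb R$. Then
\begin{align}\label{eq:bulk}
\frac1r\int_B|f-c_B|\,dy\lesssim T(B)+N_1(Q)
\end{align}
and
\begin{align}\label{eq:anyconstant}
O(B)\lesssim\int_{\partial B}|f-a|\,d\sigma+N_1(Q).
\end{align}
\end{lemma}

\begin{proof}
Let $r=1$ and $q\in\partial B$. For $y\in B$, consider the directions $v$
for which $L=y+\mathbb Rv$ satisfies $\dist(q,L)\ge\frac12|y-q|$. They
form a set of fixed positive measure. Apply \eqref{eq:line} with $d=1$
and $\{y_-,y_+\}=L\cap\partial B$, and integrate over these pairs $(y,v)$.
On a given line, the points $y$ that occur form a set of length at most
$4\dist(q,L)\le4|y_\pm-q|$. Hence
\begin{align*}
\int_B|f-a|\,dy\lesssim N_1(Q)+\int_{\partial B}|f(y)-a||y-q|\,d\sigma(y).
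\end{align*}
The choice $a=c_B$ gives \eqref{eq:bulk}. Since
$|c_B-a|\lesssim\int_B|f-a|$, we also obtain \eqref{eq:anyconstant}.
\end{proof}

The trace also controls the oscillation of $f$ inside the ball at the
Whitney scale. For $y\in B$, let $d_B(y):=\dist(y,\partial B)$ and
\begin{align*}
g_B(y):=d_B(y)^{-n-1}\int_{B(y,d_B(y)/2)}|f(y')-f(y)|\,dy' .
\end{align*}

\begin{lemma}\label{lem:whitney}
For any ball $B=B(x,r)$, we have $\int_Bg_B\,dy\lesssim O(B)+\mm(Y_B)$.
\end{lemma}

\begin{proof}
By polar coordinates,
\begin{align*}
\int_Bg_B\,dy\lesssim\int\bigg[\iint_{y,y'\in L\cap B,\ |y-y'|\le d_B(y)/2}
\frac{|f(y')-f(y)|}{d_B(y)^2}\,dy'\,dy\bigg]dL,
\end{align*}
where the inner integrals are one-dimensional. Let $G_t:=\{f>t\}$ for
$t>c_B$ and $G_t:=\{f<t\}$ for $t<c_B$. Then
$|f(y')-f(y)|\le\int\sum_I|\mathbf 1_I(y')-\mathbf 1_I(y)|\,dt$, where $I$
runs over all components of $L\cap G_t$. If
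$\mathbf 1_I(y)\ne\mathbf 1_I(y')$, then an endpoint $p$ of $I$ lies in
$[y,y']$. In that case $d_B(y)\sim d_B(p)$, both points are within $d_B(p)$
of $p$, and one of them is in $I$. So the contribution of $I$ to the
bracket is at most
\begin{align*}
C\sum_{p\in\partial I\cap B}\min\left\{1,\frac{|I|}{d_B(p)}\right\}.
\end{align*}
If $|I|>2r$ and this sum is not empty, then $I$ contains a point of
$L\cap\partial B$. These intervals contribute at most
$C\iint\#(L\cap\partial B\cap G_t)\,dt\,dL\lesssim O(B)$.
If $|I|\le2r$, take the least $i\ge0$ with $2^i|I|\ge d_B(p)+|I|/2$. Then
$2^i|I|\le2d_B(p)+|I|\le4r$. Thus $(y_I,2^i|I|)\in Y_B$ and
$2^{-i}\ge\frac13\min\{1,|I|/d_B(p)\}$, so these intervals contribute at
most $C\mm(Y_B)$.
\end{proof}

Finally, a large trace that is not due to short intervals forces the mean
of $f$ to increase when the ball is moved in the direction $e_Q$.

\begin{lemma}\label{lem:increase}
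There is $\eta_0\in(0,\frac1{10}]$, depending only on $n$, such that, for
any ball $B$ attached to $Q$ and any $v\in\Sn$ with $|v-e_Q|\le\eta_0$,
\begin{align*}
v\cdot\int_B\nabla f\,dy\ge\eta_0O(B)-C\left[\mm(Y_B)+D_Q+N_1(Q)\right].
\end{align*}
\end{lemma}

\begin{proof}
Let $r=1$, $S:=\partial B$, $e:=e_Q$, and $G:=\int_B\nabla f$. For a line
of direction $v$ that enters $B$ at $p_-$ and leaves it at $p_+$, consider
$|f(p_+)-f(p_-)|$ and $[f(p_-)-f(p_+)]_+$. Let $X(v)$ and $X_-(v)$ be
their integrals over all such lines. Then $v\cdot G=X(v)-2X_-(v)$.

Suppose that $f(p_+)<t<f(p_-)$ and that the components of
$L\setminus\{f=t\}$ containing $p_-$ and $p_+$ are both longer than $2$.
Choose in them segments of length $2$ containing $p_-$ and $p_+$. Take the
first half of the former segment and the second half of the latter. If $y$
and $y+sv$ belong to these halves, then $2\le s\le6$ and $f(y)>t>f(y+sv)$.
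The remaining levels $t$ are counted by $b_1(p_-,v)+b_1(p_+,v)$.
Therefore, by \eqref{eq:crofton} and Lemma~\ref{lem:direction},
\begin{align*}
\int_{v\cdot e\ge\eta}X_-(v)\,dv
\lesssim\mm(Y_B)+\int_{v\cdot e\ge\eta}\int_2^6\int_{30Q}
[f(y)-f(y+sv)]_+\,dy\,ds\,dv\lesssim\mm(Y_B)+D_Q .
\end{align*}

For fixed $y\in S$, the map sending $v$ to the other endpoint $y'$ of the
chord through $y$ is Lipschitz and onto $S$. If $|(y-y')\cdot e|\ge2\eta$,
then $|v\cdot e|\ge\eta$ and $|v\cdot\nu(y)|\ge\eta$. Since $X$ is even,
\begin{align*}
\int_{v\cdot e\ge\eta}X(v)\,dv\gtrsim
\iint_{|(y-y')\cdot e|\ge2\eta}|f(y)-f(y')|\,d\sigma\,d\sigma
\ge\frac14\iint_{S\times S}|f(y)-f(y')|\,d\sigma\,d\sigma .
\end{align*}
In the last step we used the triangle inequality and the choice of $\eta$:
for any $y,y'\in S$, at least half of the points $y''\in S$ satisfy both
$|(y-y'')\cdot e|\ge2\eta$ and $|(y'-y'')\cdot e|\ge2\eta$.
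By \eqref{eq:anyconstant}, the right-hand side is at least $cO(B)-CN_1(Q)$.
As $\int_{v\cdot e\ge\eta}v\,dv$ is a positive multiple of $e$, we find that
$e\cdot G\ge cO(B)-C[\mm(Y_B)+D_Q+N_1(Q)]$. The divergence theorem gives
$|G|\le O(B)$, so $\eta_0:=\min\{\frac c2,\frac1{10}\}$ has the required property.
\end{proof}

\section{Packing Estimates for Rough Balls}\label{sec:rough}

Given $A\ge1$, we call a ball $B$ \emph{rough} if $O(B)\le A\,\mm(Y_B)$.
This section is devoted to the following result. The supremum of the empty
set is taken to be $0$.

\begin{proposition}\label{pro:rough}
The numbers
\begin{align*}
T_Q:=\sup\{T(B):B\text{ is rough and attached to }Q\}
\end{align*}
form a Carleson family, with a constant depending only on $n$ and $A$.
\end{proposition}

Subsection~\ref{sec:incidence} shows that, up to summable errors, the
atoms in $Y_B$ cluster at a single point. Subsection~\ref{sec:compare}
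compares balls whose clusters share an atom, and
Subsection~\ref{sec:cordoba} completes the proof.

In all three subsections, we fix $R\in\mathscr D$ and a finite family
$\mathcal B$ of balls attached to distinct dyadic subcubes of $R$. We put
$\mathcal E:=\int_{\Lambda R}|\nabla f|$ and
$Y:=\bigcup_{B\in\mathcal B}Y_B$. By \eqref{eq:taumass},
$\mm(Y)\lesssim\mathcal E$.

\subsection{An Incidence Estimate for Spheres}\label{sec:incidence}

For $B=B(x,r)$, $q\in\partial B$, and $\epsilon>0$, let
\begin{align*}
Z_B(q,\epsilon):=\{(y,\delta)\in Y_B:|y-q|\le\epsilon r,\ \delta\le\epsilon r\}.
\end{align*}
It is essential that the loss in the next lemma is only logarithmic.

\begin{lemma}\label{lem:incidence}
There are points $q_B\in\partial B$, $B\in\mathcal B$, such that, for any
$\epsilon\in(0,\frac12]$,
\begin{align*}
\sum_{B\in\mathcal B}\mm(Y_B\setminus Z_B(q_B,\epsilon))
\lesssim\left(\log\frac1\epsilon\right)^3\mathcal E .
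\end{align*}
\end{lemma}

\begin{proof}
We replace $\mm$ by its restriction to $Y$.

\emph{Step 1: Reduction to a fixed $\epsilon$.}
Let $F_B(\epsilon)$ be the minimum of $\mm(Y_B\setminus Z_B(q,\epsilon))$
over $q\in\partial B$. By lower semicontinuity, it is attained at some
$q_\epsilon$. Consider those $\epsilon$ for which
$F_B(\epsilon)<\frac12\mm(Y_B)$. If $\epsilon'\le\epsilon$ are two of them,
then the corresponding sets $Z_B$ meet, so
$|q_\epsilon-q_{\epsilon'}|\le2\epsilon r$. By compactness, some
$q_B\in\partial B$ satisfies $|q_B-q_\epsilon|\le2\epsilon r$ for all of
them. Then $\mm(Y_B\setminus Z_B(q_B,3\epsilon))\le2F_B(\epsilon)$ for
every $\epsilon>0$. As $F_B$ is nonincreasing, it suffices to prove that,
for $\epsilon$ smaller than a dimensional constant,
\begin{align}\label{eq:fixedeps}
\sum_{B\in\mathcal B}F_B(\epsilon)\lesssim\left(\log\frac1\epsilon\right)^3\mm(Y).
\end{align}

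By the one-third trick (see \cite[p.~479]{MTT}), each $2B$ is contained in
a cube $Q$ of one of $3^n$ shifted dyadic grids, with $\ell(Q)\sim r$.
A cube is used by boundedly many balls. We may thus work in one grid and
assume that each cube is used at most once. Choose $h=2^{-m}$, $m\in\mathbb N$,
with $\epsilon^5/2<h\le\epsilon^5$. By the \emph{children} of $Q$ we mean
its dyadic subcubes $P$ with $\ell(P)=h\ell(Q)$. Put
\begin{align*}
\widehat Q:=Q\times(0,h\ell(Q)]\quad\text{and}\quad
n_Q:=\mm\left(Q\times(h^2\ell(Q),h\ell(Q)]\right).
\end{align*}
An atom of $Y_B$ that lies in no $\widehat P$ has $h^2r\lesssim\delta\le4r$.
For a given atom this happens for at most $Cm$ balls. Such atoms therefore
contribute at most $Cm\,\mm(Y)$ to \eqref{eq:fixedeps}, and we disregard them.

\emph{Step 2: A potential.}
Let $\Sigma\subset\Sn$ be an $h$-net with $\#\Sigma\lesssim h^{1-n}$, and
let $C_1$ be a large dimensional constant. For $\omega\in\Sigma$, call a
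Borel set of atoms \emph{$\omega$-flat} if any two of its elements satisfy
\begin{align*}
|(y-y')\cdot\omega|\le C_1h|y-y'|+2(\delta+\delta').
\end{align*}
Let $u_Q(\omega)$ be the supremum of the masses of the $\omega$-flat subsets
of $\widehat Q$. We combine the different directions by a regularized rank.
Let $\xi_\omega:=(5\omega/\epsilon)^{\otimes n}\in\mathbb R^{n^n}$ and,
for $V\subset\Sigma$,
\begin{align*}
\mathsf A_V:=\mathrm{Id}+\sum_{\omega\in V}\xi_\omega\xi_\omega^{\mathsf T},
\qquad\rk(V):=\log\det\mathsf A_V .
\end{align*}
Then $0\le\rk\le K$ for some $K\ge1$ with $K\sim\log\frac1\epsilon$. For
$\omega\notin V$,
\begin{align}\label{eq:increment}
\rk(V\cup\{\omega\})-\rk(V)
=\log\left(1+\xi_\omega\cdot\mathsf A_V^{-1}\xi_\omega\right).
\end{align}
This increment is nonnegative, and it does not increase when $V$ is enlarged.
Let $\chi(s):=2Ks-\frac12s^2$, so that $\chi'\ge1$ on $[0,K]$, and define
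\begin{align*}
\Pi(Q):=\int_0^\infty\chi(\rk(\{u_Q>t\}))\,dt\in\left[0,2K^2\mm(\widehat Q)\right].
\end{align*}

\emph{Step 3: Comparison of a cube with its children.}
Fix any cube $Q$ of the grid. For each $\omega$, take a maximizing sequence
for $u_Q(\omega)$. Passing to a subsequence, we may assume that all its
members meet the same boxes $\widehat P$. Let $H_P$ be the set of all
$\omega$ whose sequence meets $\widehat P$. Then
\begin{align}\label{eq:subadditive}
u_Q(\omega)\le n_Q+\sum_{P:\ \omega\in H_P}u_P(\omega).
\end{align}
List $\Sigma=\{\omega_1,\omega_2,\ldots\}$ in order of nonincreasing $u_Q$.
For $V\subset\Sigma$, let $J(V)$ be the union of the disjoint intervals
$(\rk\{\omega_1,\ldots,\omega_{i-1}\},\rk\{\omega_1,\ldots,\omega_i\}]$ over
all $\omega_i\in V$. The monotonicity of the increments
\eqref{eq:increment} gives $|J(V)|\le\rk(V)$. By \eqref{eq:subadditive},
\begin{align*}
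\Pi(Q)=\sum_{\omega\in\Sigma}u_Q(\omega)\int_{J(\{\omega\})}\chi'
\le2K^2n_Q+\sum_P\int_0^\infty\int_{J(H_P\cap\{u_P>t\})}\chi'(s)\,ds\,dt .
\end{align*}
With $\Delta_P(V):=\chi(\rk(V))-\int_{J(H_P\cap V)}\chi'$, this reads
\begin{align}\label{eq:loss}
\sum_P\int_0^\infty\Delta_P(\{u_P>t\})\,dt\le2K^2n_Q+\sum_P\Pi(P)-\Pi(Q).
\end{align}
Write $G:=J(H_P\cap V)$, $g:=|G|\le\rk(V)$, and
$k:=|[0,g]\setminus G|=|G\setminus[0,g]|$. Then
\begin{align*}
\chi(g)-\int_G\chi'=\int_{G\setminus[0,g]}(s-g)\,ds
+\int_{[0,g]\setminus G}(g-s)\,ds\ge k^2,
\end{align*}
and hence
\begin{align}\label{eq:slack}
\Delta_P(V)\ge[\rk(V)-g]+k^2\ge0 .
\end{align}

\emph{Step 4: Use of the curvature.}
Suppose now that $Q$ is used by $B=B(x,r)$. Call a child $P$
\emph{occupied} if $Y_B\cap\widehat P\ne\emptyset$. For such $P$, choose
$p_P\in\partial B$ within $Chr$ of $P$, and $\omega_P\in\Sigma$ within $h$
of $(p_P-x)/r$. A chord of a sphere is orthogonal to the sum of the normals
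at its endpoints. Projecting atoms radially onto $\partial B$, we see that
$Y_B\cap\widehat P$ is $\omega_P$-flat if $C_1$ is large enough. Thus
\begin{align}\label{eq:occupied}
u_P(\omega_P)\ge\mm(Y_B\cap\widehat P).
\end{align}
Call an occupied child \emph{exceptional} if $\Delta_P(V)<\frac1{100}$ for
some $V\ni\omega_P$. We claim that any two exceptional children satisfy
$|p_P-p_{P'}|<\epsilon r/2$.

Suppose not. Let $V,G,g,k$ and $V',G',g',k'$ be the corresponding objects,
with $g\le g'$. Put $V_0:=H_P\cap H_{P'}\cap V\cap V'$. By \eqref{eq:slack},
\begin{align}\label{eq:nearlyspanned}
\rk(V_0)\ge|J(V_0)|=|G\cap G'|\ge g-k-k'\ge\rk(V)-0.21 .
\end{align}
Let $v$ be the unit vector in the direction of $p_P-p_{P'}$. For
$\omega\in V_0$, some $\omega$-flat set meets both $\widehat P$ and
$\widehat{P'}$, so $|v\cdot\omega|\lesssim h/\epsilon$. On the other hand,
\begin{align*}
|v\cdot\omega_P|\ge\frac{|p_P-p_{P'}|}{2r}-h\ge\frac\epsilon5 .
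\end{align*}
In particular, $\omega_P\notin V_0$. The unit vector $\zeta:=v^{\otimes n}$
satisfies $|\zeta\cdot\xi_{\omega_P}|\ge1$ and, since $\epsilon$ is small,
\begin{align*}
\zeta\cdot\mathsf A_{V_0}\zeta\le1+Ch^{1-n}(h/\epsilon^2)^{2n}\le2 .
\end{align*}
The Cauchy--Schwarz inequality gives
$\xi_{\omega_P}\cdot\mathsf A_{V_0}^{-1}\xi_{\omega_P}\ge\frac12$. By
\eqref{eq:increment}, $\rk(V)\ge\rk(V_0)+\log\frac32$. This contradicts
\eqref{eq:nearlyspanned} and proves the claim.

Consequently, for a suitable $q\in\partial B$, the set $Z_B(q,\epsilon)$
contains $Y_B\cap\widehat P$ for every exceptional $P$. For the other
children, \eqref{eq:loss}, \eqref{eq:slack}, and \eqref{eq:occupied} give
\begin{align*}
\frac1{100}\sum_{P\text{ not exceptional}}\mm(Y_B\cap\widehat P)
\le2K^2n_Q+\sum_P\Pi(P)-\Pi(Q).
\end{align*}
By Step 3, the right-hand side is nonnegative for every $Q$ in the grid.
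Sum it over all cubes whose generation lies in a bounded interval and in a
fixed residue class modulo $m$. The potentials telescope and the boxes
defining $n_Q$ are disjoint, so the sum is at most $4K^2\mm(Y)$. There are
$m\sim\log\frac1\epsilon$ residue classes. This proves \eqref{eq:fixedeps}
and Lemma~\ref{lem:incidence}.
\end{proof}

\subsection{Balls with a Common Atom}\label{sec:compare}

Fix $\theta\in\{1,\frac12,\frac14,\ldots\}$ and put $\epsilon:=c_0\theta^2$,
where $c_0$ is a small dimensional constant. For $B=B(x,r)\in\mathcal B$, let
\begin{gather*}
Z_B:=Z_B(q_B,\epsilon),\qquad W_B:=\mm(Y_B\setminus Z_B),\qquad
\omega_B:=\frac{q_B-x}r,\\
\Gamma_B:=\{y\in\partial B:\theta r<|y-q_B|\le2\theta r\},\qquad
\beta_B:=\int_{\Gamma_B}|f-c_B|\,d\sigma .
\end{gather*}
For $B'=B(x',r')\in\mathcal B$, we write $B\prec B'$ if $r\le\epsilon r'$,
$Z_B\cap Z_{B'}\ne\emptyset$, and $|\omega_B-\omega_{B'}|\le\frac1{10}$.
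In this case, let
\begin{align*}
\Omega(B,B'):=B(x,6r)\cap B\left(x',r'-\tfrac18\theta^2r\right)
\quad\text{and}\quad\pi(B,B'):=\int_{\Omega(B,B')}g_{B'}\,dy .
\end{align*}
We show that a larger ball with nearly the same normal detects the trace
$\beta_B$, and that, of two larger balls with separated normals, at least
one detects it.

\begin{lemma}\label{lem:compare}
Let $B\in\mathcal B$ be attached to $Q$.
\begin{enumerate}[{\rm(i)}]
\item If $B\prec B'$, then $\frac18\theta^2r<d_{B'}\le8r$ on $\Omega(B,B')$.
\item If $B\prec B'$ and $|\omega_B-\omega_{B'}|\le\frac\theta{16}$, then
$\beta_B\lesssim W_B+\pi(B,B')$.
\item If $B\prec B'$, $B\prec B''$, and
$\phi:=|\omega_{B'}-\omega_{B''}|\ge100\theta$, then
\begin{align*}
\beta_B\lesssim W_B+\phi^{-1}N_\theta(Q)+\pi(B,B')+\pi(B,B'').
\end{align*}
\end{enumerate}
\end{lemma}

\begin{proof}
Let $r=1$ and $q_B=0$, and write $\omega,\omega',\omega''$ for the three
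normals. Take $(y,\delta)\in Z_B\cap Z_{B'}$. Then $|y|\le\epsilon$,
$\dist(y,\partial B')\le\epsilon$, and the direction of $y-x'$ is within
$2\epsilon$ of $\omega'$. Since $r'\ge1/\epsilon$, Taylor's formula at $y$
shows that, if $c_0$ is small,
\begin{align}\label{eq:halfspace}
\big|r'-|p-x'|+p\cdot\omega'\big|\le C\epsilon\le\frac{\theta^2}{16},
\quad\forall\,p\in B(x,6).
\end{align}
This implies (i), and also that the convex set $\Omega:=\Omega(B,B')$
contains $B(x,\frac12)$.

Fix $\varphi\in C_{\rm c}^\infty(B(0,\frac12))$ with integral $1$, and put
$\widetilde f(p):=\int\varphi(z)f(p+d_{B'}(p)z)\,dz$ for $p\in B'$.
Write this as an integral of $f$ against a kernel of mass $1$ and
differentiate the kernel. This gives $|\nabla\widetilde f|\lesssim g_{B'}$
and $|f-\widetilde f|\lesssim d_{B'}g_{B'}$ almost everywhere. In
particular, $|\widetilde f_{B(x,\frac12)}-c_B|\lesssim\pi(B,B')$.
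Applying Lemma~\ref{lem:layer} to $\widetilde f$, we obtain
\begin{align}\label{eq:layer}
\int_{\Omega\cap\{d_{B'}<h\}}|f-c_B|\,dp\lesssim h\,\pi(B,B'),
\quad\forall\,h>0 .
\end{align}
Moreover, if $d\le\theta/4$, then no atom $(y,\delta)$ with
$\dist(y,\Gamma_B)\le d$ belongs to $Z_B$. So Lemma~\ref{lem:trace} gives
\begin{align}\label{eq:beta}
\beta_B\lesssim W_B+\frac1d\int_{\{\dist(\cdot,\Gamma_B)<d\}}|f-c_B|\,dp .
\end{align}

To prove (ii), note that $-y\cdot\omega=\frac12|y|^2\in(\frac12\theta^2,2\theta^2]$
and $|y\cdot(\omega-\omega')|\le\frac18\theta^2$ for $y\in\Gamma_B$.
Let $d:=\frac18\theta^2$. By \eqref{eq:halfspace}, the $d$-neighborhood of
$\Gamma_B$ is contained in $\Omega\cap\{d_{B'}<3\theta^2\}$. Now combine
\eqref{eq:beta} and \eqref{eq:layer}.

To prove (iii), use \eqref{eq:beta} with $d:=\theta/4$. It remains to
estimate $\theta^{-1}\int_{B(0,3\theta)}|f-c_B|$. Let
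\begin{align*}
\mathcal F:=\left\{v\in\Sn:v\cdot(\omega''-\omega')\ge\frac\phi2,\
|v\cdot(\omega'+\omega'')|\le\frac\phi4\right\}.
\end{align*}
The vectors $\omega''\pm\omega'$ are orthogonal and $\phi\le\frac15$, so
$\sigma(\mathcal F)\sim\phi$. For $v\in\mathcal F$, both $-v\cdot\omega'$ and
$v\cdot\omega''$ lie in $[\frac\phi8,\phi]$. If $y\in B(0,3\theta)$ and
$s\in(\frac12,1)$, then \eqref{eq:halfspace} and $\phi\ge100\theta$ imply that
\begin{align*}
y+sv\in\Omega(B,B')\cap\{d_{B'}<2\phi\}\quad\text{and}\quad
y-sv\in\Omega(B,B'')\cap\{d_{B''}<2\phi\}.
\end{align*}
If $(v,s)$ is uniformly distributed on $\mathcal F\times(\frac12,1)$, these
points have densities at most $C/\phi$. Averaging \eqref{eq:line} and using
\eqref{eq:layer} for $B'$ and $B''$, we find that
\begin{align*}
|f(y)-c_B|\lesssim\frac1\phi\int_\Sn b_1(y,v)\,dv+\pi(B,B')+\pi(B,B'').
\end{align*}
We integrate this over $y\in B(0,3\theta)$. Since
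\begin{align*}
\int_\Sn\int_{B(0,3\theta)}b_1(y,v)\,dy\,dv
=\int_{\{|I|\le2\}}|I\cap B(0,3\theta)|\,d\tau(I)\lesssim\theta N_\theta(Q),
\end{align*}
assertion (iii) follows.
\end{proof}

\subsection{Proof of Proposition~\ref{pro:rough}}\label{sec:cordoba}

\begin{proof}[Proof of Proposition~\ref{pro:rough}]
In this proof, constants may depend on $A$. Assume that all balls in
$\mathcal B$ are rough. We have to show that
$\sum_{B\in\mathcal B}T(B)\lesssim\mathcal E$. Let $\kappa:=\frac1{4n}$.
We claim that, for each dyadic $\theta\le1$ and with $\mathcal L:=\log\frac2\theta$,
\begin{align}\label{eq:goal}
\sum_{B\in\mathcal B}\beta_B\lesssim
\left(\mathcal L^3+\mathcal L\theta^{\kappa-1}+\mathcal L\theta^{-\frac12}\right)\mathcal E .
\end{align}
This suffices: $T(B)$ is at most the sum over $\theta$ of $2\theta\beta_B$,
and the right-hand side of \eqref{eq:goal}, multiplied by $\theta$, is summable.

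Fix $\theta$ and a large constant $C_2\ge2A$. By Lemma~\ref{lem:incidence}
and the packing of $N_\theta$, the balls with
\begin{align*}
\beta_B\le C_2\left[W_B+\theta^{\kappa-1}N_\theta(Q)\right]
\end{align*}
contribute at most $C(\mathcal L^3+\mathcal L\theta^{\kappa-1})\mathcal E$.
We discard them. Splitting the remaining family into boundedly many parts,
we may assume that any two of the normals $\omega_B$ differ by at most
$\frac1{10}$. For a remaining ball,
$2AW_B<\beta_B\le O(B)\le A\,\mm(Y_B)$. Hence
$\mm(Z_B)\ge\frac12\mm(Y_B)>0$ and, by Lemma~\ref{lem:whitney},
\begin{align}\label{eq:budget}
p_B:=\frac{\beta_B}{\mm(Z_B)}\le2A\quad\text{and}\quad
\int_Bg_B\,dy\lesssim\mm(Z_B).
\end{align}
If $C_2$ is large enough, the terms $W_B$ and, when
$\phi\ge100\theta^{1-\kappa}$, $\phi^{-1}N_\theta(Q)$ can be absorbed in
Lemma~\ref{lem:compare}. Thus there is $C_3$ such that
$\beta_B\le C_3\pi(B,B')$ in case (ii), and
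$\beta_B\le C_3\max\{\pi(B,B'),\pi(B,B'')\}$ in case (iii) with
$\phi\ge100\theta^{1-\kappa}$.

We say that two balls $B$ and $B'$ with radii $r\le r'$ are \emph{linked} if
\begin{enumerate}[{\rm(a)}]
\item $r>\epsilon r'$ (this includes $B=B'$), or
\item $B\prec B'$ and $\beta_B\le C_3\pi(B,B')$.
\end{enumerate}
Fix $B'$. An atom belongs to $Z_B$ for at most $C\mathcal L$ balls $B$ as
in (a). By Lemma~\ref{lem:compare}(i), a point belongs to $\Omega(B,B')$ for
at most $C\mathcal L$ balls $B$ as in (b). Using
$p_B\,\mm(Z_B\cap Z_{B'})\le\beta_B$ for the latter, we deduce from
\eqref{eq:budget} that
\begin{align*}
\sum_{B\text{ linked to }B',\ r\le r'}p_B\,\mm(Z_B\cap Z_{B'})
\lesssim\mathcal L\,\mm(Z_{B'})+\mathcal L\int_{B'}g_{B'}\,dy
\lesssim\mathcal L\,\mm(Z_{B'}).
\end{align*}
Multiplying by $p_{B'}$ and summing, we obtain
\begin{align}\label{eq:linked}
\sum_{B,B'\text{ linked}}p_Bp_{B'}\,\mm(Z_B\cap Z_{B'})
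\lesssim\mathcal L\sum_B\beta_B .
\end{align}

Now consider balls whose sets $Z_B$ have a common atom, and suppose that no
two of them are linked. They are totally ordered by $\prec$. By case (ii),
their normals are $\frac\theta{16}$-separated. By case (iii), applied to the
smallest ball, the normals of all the others are within
$100\theta^{1-\kappa}$ of one another. Hence there are fewer than $k$ such
balls, for some integer $k\lesssim\theta^{-\kappa(n-1)}\le\theta^{-\frac14}$.

Let $\Xi:=\sum_Bp_B\mathbf 1_{Z_B}$. At an atom where $\Xi>0$, choose $k$
balls independently, with probabilities $p_B\mathbf 1_{Z_B}/\Xi$. Two of them
are always linked, so a given pair of choices is linked with probability at
least $k^{-2}$. This means that
\begin{align*}
\Xi^2\le k^2\sum_{B,B'\text{ linked}}p_Bp_{B'}\mathbf 1_{Z_B\cap Z_{B'}} .
\end{align*}
From this, the Cauchy--Schwarz inequality, and \eqref{eq:linked}, we conclude that
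\begin{align*}
\bigg(\sum_B\beta_B\bigg)^2=\left(\int_Y\Xi\,d\mm\right)^2
\le\mm(Y)\int_Y\Xi^2\,d\mm
\lesssim\theta^{-\frac12}\mathcal L\,\mathcal E\sum_B\beta_B .
\end{align*}
This gives \eqref{eq:goal} and proves Proposition~\ref{pro:rough}.
\end{proof}

\section{Proofs of Theorem~\ref{thm:main} and Its Consequences}\label{sec:proofs}

We deduce Theorem~\ref{thm:main} from a pointwise estimate. Note that $Mf$
is Lipschitz, because $f$ is.

\begin{proposition}\label{pro:domination}
There is a Carleson family $\{a_Q\}_{Q\in\mathscr D}$ such that, at every
point $x$ where $Mf$ is differentiable and $Mf(x)>f(x)$,
\begin{align*}
|\nabla Mf(x)|\le\sup_{Q\in\mathscr D,\,Q\ni x}\frac{a_Q}{|Q|}.
\end{align*}
\end{proposition}

We take the roughness constant $A$ to be a sufficiently large dimensional
constant, as required in Steps 2 and 3 below. The numbers
$h_Q:=T_Q+D_Q+N_1(Q)$ then form a Carleson family.

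\begin{lemma}\label{lem:dichotomy}
There are positive dimensional constants $C_4$ and $\zeta$ with the following
property. Let $x$ be as in Proposition~\ref{pro:domination} and let
$\rho:=|\nabla Mf(x)|$. Suppose that $\rho>C_4h_Q/|Q|$ for every dyadic
$Q\ni x$. Then there are $s>0$ and an open set $E\subset B(x,2s)$ such that
\begin{align}\label{eq:charge}
\rho s^n\lesssim\int_E|\nabla f|\,dy
\end{align}
and
\begin{align}\label{eq:record}
Mf(x)<f(y)<Mf(y'),\quad\forall\,y\in E,\ \forall\,y'\in B(y,\zeta s).
\end{align}
\end{lemma}

\begin{proof}
As $\lambda:=Mf(x)>f(x)\ge0$, there is a ball $B=B(x,r)$ with $f_B=\lambda$.
It is attached to a dyadic cube $Q\ni x$. Let $r=1$, $S:=\partial B$, and
$e:=e_Q$. Then $h_Q<\rho/C_4$. We choose $C_4$ last, so every error of the
form $Ch_Q$ can be absorbed into a term $c\rho$. Put
\begin{align*}
u(z):=f_{B+z}-\lambda\quad\text{and}\quad
\mathcal K:=\left\{z\ne0:\left|\frac z{|z|}-e\right|\le\eta_0\right\}.
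\end{align*}
We have $Mf(x+z)\ge\lambda+u(z)$, with equality at $z=0$. This and the
optimality of the radius give
\begin{align}\label{eq:optimal}
\nabla Mf(x)=\frac1{|B|}\int_B\nabla f\,dy,\qquad
\int_S(f-\lambda)\,d\sigma=0,\qquad c_B\le\lambda .
\end{align}

\emph{Step 1: $B$ is not rough.}
By \eqref{eq:optimal} and the divergence theorem, for any $q\in S$,
\begin{align*}
|B|\,\nabla Mf(x)=\int_S[f(y)-\lambda](y-q)\,d\sigma(y).
\end{align*}
By \eqref{eq:bulk}, $|\lambda-c_B|\lesssim T(B)+N_1(Q)$, and hence
$\rho\lesssim T(B)+N_1(Q)$. Thus $T(B)>h_Q\ge T_Q$, and $B$ is not rough.

\emph{Step 2: There is $c_1>0$ such that}
\begin{align}\label{eq:macro}
u(z)\ge c_1\rho,\quad\forall\,z\in\mathcal K\text{ with }\tfrac18\le|z|\le4 .
\end{align}
Let $U:=B(\frac e{20},\frac1{100})$. For $z'\in U$,
Lemma~\ref{lem:direction} applies to both $z'$ and $z-z'$. Therefore
\begin{align*}
\int_B|f(y+z')-f(y)|\,dy\le|B|u(z')+CD_Q\le|B|u(z)+C'D_Q=:H .
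\end{align*}
Take a standard bump function $\varphi\in C_{\rm c}^\infty(U)$ with integral
$1$, and put $g:=\int\varphi(z')f(\cdot+z')\,dz'$. Since
$\int\nabla\varphi=0$, we have $\int_B(|g-f|+|\nabla g|)\lesssim H$. The
Poincar\'e inequality gives $\int_B|f-\lambda|\lesssim H$, and then
$\int_{B+z'}|f-\lambda|\lesssim H$ for all $z'\in U$. With $d:=\frac1{200}$,
boundedly many of these balls cover $B(x+\frac e{20},1+d)$. One more
application of Lemma~\ref{lem:direction} yields
\begin{align*}
\int_{B(x,1+d)}(f-\lambda)_+\,dy\lesssim H+D_Q .
\end{align*}
By \eqref{eq:anyconstant}, \eqref{eq:optimal}, and Lemma~\ref{lem:trace},
\begin{align*}
O(B)\lesssim\int_S(f-\lambda)_+\,d\sigma+N_1(Q)\lesssim\mm(Y_B)+H+h_Q,
\end{align*}
with constants independent of $A$. Since $\mm(Y_B)<O(B)/A$, we get
$\rho\lesssim O(B)\lesssim H+h_Q$ if $A$ is large. This proves \eqref{eq:macro}.

\emph{Step 3: If $\int_{B(x,\frac12)}|f-c_B|\gtrsim\rho$, then there is
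$c_2>0$ such that}
\begin{align}\label{eq:micro}
u(z)\ge c_2\rho|z|,\quad\forall\,z\in\mathcal K\text{ with }|z|\le4 .
\end{align}
Let $B':=B+z'$ with $|z'|\le\frac18$. This ball is attached to $Q$ and
contains $B(x,\frac12)$. By \eqref{eq:bulk},
\begin{align*}
\rho\lesssim\int_{B'}|f-c_{B'}|\,dy\lesssim T(B')+N_1(Q).
\end{align*}
Hence $2O(B')\ge T(B')\gtrsim\rho$ and $T(B')>T_Q$, so $B'$ is not rough.
If $A$ is large, Lemma~\ref{lem:increase} gives
$v\cdot\nabla u(z')\gtrsim\rho$ for all unit vectors $v\in\mathcal K$.
Integration along rays proves \eqref{eq:micro} for $|z|\le\frac18$, and
\eqref{eq:macro} covers the remaining $z$.

\emph{Step 4: Choice of $s$.}
Let $\zeta:=\eta_0/6$, $B_s:=B(x+se,\zeta s)$, and $s_i:=3(1-\zeta)^i$ for
$i\ge0$. If $x+z\in3B_s$, then $z\in\mathcal K$ and $0.95s\le|z|\le1.05s$.
For $\gamma>0$, call $s$ \emph{$\gamma$-high} if $f>\lambda+\gamma\rho s$ on
at least half of $B_s$. By Lemma~\ref{lem:direction},
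\begin{align*}
\int_{B_3}(f_{B+e}-f)_+\,dy
\lesssim\int_{B_3}\int_{B+e}[f(y')-f(y)]_+\,dy'\,dy\lesssim D_Q .
\end{align*}
Since $f_{B+e}\ge\lambda+c_1\rho$, Chebyshev's inequality shows that $s_0=3$
is $\gamma$-high for every $\gamma\le c_1/6$.

We claim that there are $\gamma\sim1$ and $i\ge0$ such that $s:=s_i$ is
$\gamma$-high, $s':=s_{i+1}$ is not, and
\begin{align}\label{eq:above}
Mf>\lambda+\gamma\rho s\quad\text{on }3B_s .
\end{align}
First try $\gamma:=c_1/6$. If some $s_j\ge\frac15$ is not $\gamma$-high, let
$s'$ be the first such term. Then \eqref{eq:above} follows from
\eqref{eq:macro}. Otherwise, some $s_j\in[\frac15,\frac14]$ is $\gamma$-high.
Since $B_{s_j}\subset B(x,\frac12)$ and $c_B\le\lambda$, the hypothesis of
Step 3 holds. We then take $\gamma:=\min\{c_1/6,c_2/2\}$ instead. As
$f(x)<\lambda$, there is a first term $s'$ that is not $\gamma$-high, and
\eqref{eq:above} follows from \eqref{eq:micro}. This proves the claim.

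Finally, let
\begin{align*}
E:=\{y\in2B_s:\lambda+\gamma\rho s'<f(y)<\lambda+\gamma\rho s\}.
\end{align*}
Then \eqref{eq:above} implies \eqref{eq:record}. The truncation of $f$
between these two levels equals the upper level on at least half of $B_s$,
and the lower level on at least half of $B_{s'}\subset2B_s$. The levels
differ by $\gamma\zeta\rho s$. The Poincar\'e inequality for this truncation
on $2B_s$ gives \eqref{eq:charge}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:domination}]
For each $x$ to which Lemma~\ref{lem:dichotomy} applies, choose $s(x)$ and
$E(x)$ as there. For $P\in\mathscr D$, let $\rho_P$ be the supremum of
$|\nabla Mf(x)|$ over such $x\in P$ with $\ell(P)\le s(x)<2\ell(P)$.
If $\rho_P>0$, choose one such point $x_P$ with
$|\nabla Mf(x_P)|\ge\rho_P/2$. By \eqref{eq:charge},
\begin{align*}
\rho_P|P|\lesssim\int_{E(x_P)}|\nabla f|\,dy,\quad\text{and}\quad E(x_P)\subset9P .
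\end{align*}
Let $y\in E(x_P)\cap E(x_{P'})$. If $2s(x_{P'})\le\zeta s(x_P)$, then
$x_{P'}\in B(y,\zeta s(x_P))$. Applying \eqref{eq:record} to both points,
we would get $Mf(x_{P'})<f(y)<Mf(x_{P'})$. By symmetry,
$\ell(P)\sim\ell(P')$, so the sets $E(x_P)$ have bounded overlap. Thus
$\{\rho_P|P|\}_P$ is a Carleson family, and we take
$a_Q:=C_4h_Q+\rho_Q|Q|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
First let $f\in C_{\rm c}^\infty(\Rn)$ be nonnegative. Almost everywhere on
$\{Mf=f\}$ we have $\nabla Mf=\nabla f$, and $w\le Mw$ almost everywhere.
By Proposition~\ref{pro:domination} and Lemma~\ref{lem:carleson},
\begin{align*}
\int_\Rn|\nabla Mf|w\,dx\le\int_\Rn|\nabla f|w\,dx+\sum_{Q\in\mathscr D}a_Qw_Q
\lesssim\int_\Rn|\nabla f|Mw\,dx .
\end{align*}

For general $f\in W^{1,1}(\Rn)$, choose nonnegative
$f_k\in C_{\rm c}^\infty(\Rn)$ converging to $|f|$ in $W^{1,1}(\Rn)$. By the
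Sobolev and maximal inequalities, $Mf_k\to Mf$ in $L^{\frac n{n-1}}(\Rn)$.
For a measurable set $U$ and $t>0$, the case just proved, with
$w=\mathbf 1_U$, gives
\begin{align*}
\int_U|\nabla Mf_k|\,dx\lesssim t\|\nabla f_k\|_{L^1(\Rn)}
+\int_{\{M\mathbf 1_U>t\}}|\nabla f_k|\,dx .
\end{align*}
Here $|\{M\mathbf 1_U>t\}|\lesssim|U|/t$, and $\{\nabla f_k\}$ converges in
$L^1$. Hence the $L^1$-bounded sequence $\{\nabla Mf_k\}$ is uniformly
integrable. By the Dunford--Pettis theorem, $Mf\in W^{1,1}_{\rm loc}(\Rn)$
and $\nabla Mf_k\to\nabla Mf$ weakly in $L^1_{\rm loc}$. If $w$ is bounded,
then so is $Mw$, and \eqref{eq:main} follows by weak lower semicontinuity.
For an arbitrary weight, apply this to $\min\{w,j\}$ and let $j\to\infty$.
\end{proof}

We turn to the corollaries.

\begin{proof}[Proof of Corollary~\ref{cor:measure}]
Let $w_t(y):=\mu(B(y,t))/|B(y,t)|$ for $t>0$. Then $Mw_t\le2^nM\mu$.
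For $x\in X_f$, the divergence theorem shows that
$(\nabla Mf)_{B(x,t)}\to\nabla Mf(x)$ as $t\to0$. By Fatou's lemma and
Fubini's theorem,
\begin{align*}
\int_{X_f}|\nabla Mf|\,d\mu\le\liminf_{t\to0}\int_\Rn|\nabla Mf|w_t\,dy,
\end{align*}
and Theorem~\ref{thm:main} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:vector}]
Sum \eqref{eq:main} over $j$, with $w\ge0$ of norm $1$ in $L^{p'}(\Rn)$.
Then use H\"older's inequality, the bound $\|Mw\|_{L^{p'}(\Rn)}\lesssim p$,
and duality.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:A1}]
The inequality is immediate from \eqref{eq:main}. For sharpness, fix a
nonzero $f\in C_{\rm c}^\infty(\Rn)$. The function $Mf$ is positive and
Lipschitz, and it tends to $0$ at infinity. After a translation, we may thus
assume that $0\notin\operatorname{supp}f$ and that $Mf$ has a nonzero
derivative at $0$. Then $\int_{B(0,t)}|\nabla Mf|\ge c_ft^n$ for small $t$.
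For $\delta\in(0,1)$, let $v_\delta(x):=|x|^{\delta-n}$. We have
$[v_\delta]_{A_1}\sim\delta^{-1}$ and
\begin{align*}
\int_\Rn|\nabla Mf|v_\delta\,dx
=(n-\delta)\int_0^\infty t^{\delta-n-1}\int_{B(0,t)}|\nabla Mf|\,dx\,dt
\ge\frac{c_f'}\delta,
\end{align*}
whereas $\int|\nabla f|v_\delta$ stays bounded as $\delta\to0$.
\end{proof}

It remains to treat cubes. Two faces of a cube can pass through two nearby
bumps at every scale without their normals becoming close.

\begin{proof}[Proof of Proposition~\ref{pro:cubes}]
Take $\varphi\in C_{\rm c}^\infty((-1,1))$ with $0\le\varphi\le1$ and
integral $1$. Put $\Psi(t):=\int_t^\infty\varphi$ and
$\psi(y):=\prod_{i=1}^n\varphi(y_i)$. Take $\chi\in C_{\rm c}^\infty(\Rn)$
with $0\le\chi\le1$ and $\chi=1$ on $B(0,1)$. Let $\mathbf e_1,\mathbf e_2$
be the first two coordinate vectors. For $N>40$ and $\varrho\gg N$, define
\begin{gather*}
f(y):=\chi(y/\varrho)+\psi(y-10\mathbf e_2)-\psi(y-10\mathbf e_1)\ge0,\\
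U:=\left\{x:20\le x_1\le N,\ 0\le x_2-x_1\le3,\
|x_i|\le\tfrac12x_1\text{ for }i\ge3\right\},
\end{gather*}
and $w(x):=x_1\mathbf 1_U(x)$. For $x\in U$ and $r>0$, the integral of the
last two terms of $f$ over $x+(-r,r)^n$ equals $\Psi(x_1-r)-\Psi(x_2-r)$.
Thus $M_\square f(x)\le1$ if $x_2=x_1$. If $x_2=x_1+3$, the choice
$r=x_1+1$ gives $M_\square f(x)\ge1+(2x_1+2)^{-n}$. Integrating first in
$x_2$, we obtain
\begin{align*}
\int_\Rn|\nabla M_\square f|w\,dx\gtrsim
\int_{20}^Nx_1^{-n}\,x_1\,x_1^{n-2}\,dx_1=\log\frac N{20}.
\end{align*}
On the other hand, $\int_{B(0,t)}w\lesssim t^n$ for all $t>0$, and $U$ is at
distance at least $9$ from the supports of the two bumps. So $Mw\lesssim1$ on
these supports. The cutoff contributes at most
$C\varrho^{-1}\|w\|_{L^1(\Rn)}$ to $\int|\nabla f|Mw$. Hence
$\int|\nabla f|Mw\lesssim1$ for $\varrho$ large, and we let $N\to\infty$.
\end{proof}

\end{document}
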